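\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\bV}{{\bf V}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\rest}{{\restriction}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{remark}[theorem]{Remark}

\title{The Erd\H{o}s--Dushnik--Miller theorem at singular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 03E02, 03E35; Secondary: 03E55}

\begin{document}

\begin{abstract}
We show that $\lambda\to(\lambda,\omega+1)^2$ can fail for singular $\lambda$ of any uncountable cofinality, answering a question of Erd\H{o}s, Hajnal, M\'at\'e and Rado. Moreover, every Easton function is the continuum function of a model in which the relation fails at all singular $\lambda\le 2^{\cf(\lambda)}$. So Shelah's positive theorem for $\lambda>2^{\cf(\lambda)}$ is best possible.
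\end{abstract}

\maketitle

\section{Introduction}

For the partition calculus see \cite{EHMR}. We deal with the relation
\begin{enumerate}
\item[$(*)_\lambda$]\quad $\lambda\to(\lambda,\omega+1)^2$,
\end{enumerate}
which says that every graph on $\lambda$ has an independent set of cardinality $\lambda$ or a clique of order type $\omega+1$. With $\omega$ in place of $\omega+1$ it holds for every infinite $\lambda$; this is the Erd\H{o}s--Dushnik--Miller theorem. Erd\H{o}s and Rado proved $(*)_\lambda$ for regular uncountable $\lambda$ (see \cite[Theorem 11.3]{EHMR}). It fails when $\cf(\lambda)=\aleph_0$: cut $\lambda$ into $\omega$ bounded intervals and join points of different intervals. It holds for strong limit $\lambda$ of uncountable cofinality. Question 11.4 of \cite{EHMR} asks whether it holds for every $\lambda$ of uncountable cofinality, for example $\aleph_{\omega_1}$.

The best positive result is due to Shelah \cite{Sh881}, who removed an extra hypothesis from a theorem of Shelah and Stanley \cite{ShSt419}:
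\begin{enumerate}
\item[$(**)$]\quad if $\cf(\lambda)>\aleph_0$ and $2^{\cf(\lambda)}<\lambda$ then $(*)_\lambda$ holds.
\end{enumerate}
In \cite{ShSt419} there are also models of $(*)_\lambda$ with $\lambda$ singular and $2^{\cf(\lambda)}>\lambda$. In the negative direction, Shelah and Stanley \cite{ShSt258} forced the failure of $\lambda\to(\lambda,\aleph_1)^2$ for $\lambda=\aleph_{{\mathfrak c}^+}$. In \cite{ShSt419} they announced, for a later paper, that $(*)_\lambda$ can fail for $\lambda=\aleph_{\omega_1}$ and for $\lambda=2^{\aleph_0}$. As far as we know no proof has appeared, and we do not know their method. These two statements are special cases of our results, and the announcement of them is theirs.

We prove that nothing can be added to $(**)$, at any cofinality. For any prescribed Easton function there is a model with that continuum function on the regular cardinals in which, \emph{for all $\lambda$ at once}, $(*)_\lambda$ holds only where the theorems above say it must (Conclusion \ref{easton}). No large cardinals are used. The failure is also compatible with Martin's Axiom, and with $\cf(\lambda)$ being supercompact (Conclusion \ref{more}). For cofinality $\aleph_1$ it already occurs in the usual model obtained by adding Cohen subsets of $\omega_1$ (Proposition \ref{cohen}).

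Our construction resembles the work of Magidor and Shelah \cite{MgSh} on the length of ultraproducts of Boolean algebras in two respects. The first is a supremum which is not attained; here it is the supremum of the sizes of independent sets. The structure is generated freely from pieces of growing size. A large homogeneous set is then refuted by finding many of its members which have the same projection to a small part and are independent over it. The second is to put a highly complete forcing side by side with one satisfying a chain condition, both taken from the ground model. This is clause $(\beta)$ of Theorem \ref{main}, and it lets us treat all cofinalities together.

The new ingredient is a system of ranks which forbids cliques of type $\omega+1$ but always leaves room for the edges we need to add. Ranks of finite cliques are also the tool of the positive result in \cite{ShSt419}. The property in clause $(\beta)$ is a relative of the HFD sets of Hajnal and Juh\'asz \cite{HJ}. The recursion in Proposition \ref{cohen} is modelled on Hajnal's proof \cite{Ha} that CH implies $\omega_1\not\to(\omega_1,\omega+2)^2$.

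\section{The main result}

\begin{definition}
Let $\kappa$ be regular and uncountable, and let $\chi>\kappa$ be a cardinal. The \emph{level} of $x=(i,\alpha)\in\kappa\times\chi$ is $\ell(x)=i$.
\begin{enumerate}
\item A \emph{$(\kappa,\chi)$-graph} is a graph on $\kappa\times\chi$ in which adjacent vertices have different levels. The \emph{top} of a finite nonempty clique is its member of highest level.
\item The graph is \emph{short} if no vertex $y$ has an infinite clique among its neighbours of level $<\ell(y)$.
\item A set of vertices is \emph{wide} if it meets each of $\kappa$ many levels in more than $\kappa$ points.
\item A \emph{$(\kappa,\chi)$-witness} is a short $(\kappa,\chi)$-graph with no wide independent set.
\end{enumerate}
\end{definition}

\begin{remark}\label{basic}
\begin{enumerate}
\item Shortness says that certain trees of finite sequences are well founded. So it is preserved in every extension of the universe.
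\item If there is a $(\kappa,\chi)$-witness, then $(*)_\lambda$ fails whenever $\kappa=\cf(\lambda)<\lambda\le\chi$.

[Why? Let $\langle\lambda_i:i<\kappa\rangle$ be an increasing sequence of cardinals with limit $\lambda$. Restrict the graph to $\{(i,\alpha):i<\kappa,\ \alpha<\lambda_i\}$, which has lexicographic order type $\lambda$. A subset of cardinality $\lambda$ is wide, so it is not independent. The last point of a clique of type $\omega+1$ would contradict shortness.]
\end{enumerate}
\end{remark}

\begin{theorem}\label{main}
Suppose $\aleph_0<\kappa=\kappa^{<\kappa}<\chi$. There is a forcing notion $\bP=\bP(\kappa,\chi)$ of cardinality $\chi^{<\kappa}$ which is $\kappa$-directed closed, satisfies the $\kappa^+$-c.c.\ and adds $\chi$ subsets of $\kappa$. It adds a $(\kappa,\chi)$-graph $\Gamma$ such that:
\begin{enumerate}
\item[$(\alpha)$] $\Gamma$ is short;
\item[$(\beta)$] for every $\kappa^+$-c.c.\ forcing notion $\bA\in\bV$ the following holds in $\bV^{\bP\times\bA}$. Let $X\subseteq\kappa\times\chi$ be included in no member of $([\kappa\times\chi]^{\le\kappa})^{\bV}$. Then for some $\delta<\kappa$, every $Y\in([\kappa\times\chi]^{<\kappa})^{\bV}$ consisting of vertices of level $\ge\delta$ has a common neighbour in $X$.
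\end{enumerate}
\end{theorem}

\begin{proof}
A condition is a tuple $p=(u,E,c,C,\rho)$ satisfying (a)--(c) below.
\begin{enumerate}
\item[(a)] $u\subseteq\kappa\times\chi$, $|u|<\kappa$, and $E$ is a set of pairs $(x,y)$ from $u$ with $\ell(x)<\ell(y)$. These are the edges, and $c:E\to\kappa$ labels them.
\item[(b)] For $x\in u$, $C(x)$ is a bounded subset of $\kappa$ with $\ell(x)\in C(x)$. If $(x,y)\in E$, $\xi\in C(x)$ and $\xi\le\ell(y)$, then $c(x,y)\ge\xi$.
\end{enumerate}
So $\xi\in C(x)$ is a promise that all edges going up from $x$ to levels $\ge\xi$ have labels $\ge\xi$. For a finite clique $s$ with at least two members and with top $y$, let
\[m(s)=\min\{c(x,y):x\in s\setminus\{y\}\}.\]
\begin{enumerate}
\item[(c)] $\rho$ is a function from the set of these cliques to $\kappa$. If $s\subsetneq t$ are two of them with the same top and $m(s)=m(t)$, then $\rho(t)<\rho(s)$.
\end{enumerate}
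For $w\subseteq u^p$ let $p\rest w$ be obtained by keeping only the vertices, edges and cliques inside $w$, together with their values of $C$, $c$ and $\rho$. It is a condition. We say that $q$ \emph{extends} $p$ if $u^p\subseteq u^q$, the conditions $q\rest u^p$ and $p$ have the same $E$, $c$ and $\rho$, and $C^q(x)$ end-extends $C^p(x)$ for every $x\in u^p$.

Each instance of the requirements in (b) and (c) involves finitely many objects, and $\kappa$ is regular. So the union of a directed family of fewer than $\kappa$ conditions is a condition extending all of them. A new vertex $x$ can always be added, with no edges and with $C(x)=\{\ell(x)\}$. Hence the generic filter gives a $(\kappa,\chi)$-graph $\Gamma$, and functions $c$, $C$, $\rho$ satisfying the requirements on all of it.

Given $x\ne x'$ in $u^p$, take $\xi$ above all the sets $C^p(z)$, and so above all levels in $u^p$. We may add $\xi$ to $C(x)$ and $\xi+1$ to $C(x')$. So the generic sets $C(x)$ are pairwise distinct subsets of $\kappa$. Clearly $|\bP|=\chi^{<\kappa}$.

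\begin{claim}\label{wf}
Neither in a condition nor in $\Gamma$ is there a sequence $s_0\subsetneq s_1\subsetneq\cdots$ of finite nonempty cliques with the same top. In particular $(\alpha)$ holds.
\end{claim}

\noindent{\em Proof of the Claim:}\quad
The ordinals $m(s_n)$, for $n\ge1$, do not increase, so they are eventually constant. From that point on $\rho(s_n)$ strictly decreases, which is impossible.

\begin{claim}\label{cc}
If $w=u^p\cap u^q$ and $p\rest w=q\rest w$, then $p$ and $q$ are compatible. Hence $\bP$ satisfies the $\kappa^+$-c.c.
\end{claim}

\noindent{\em Proof of the Claim:}\quad
Take the union of $p$ and $q$, adding no edges. Every clique of the union lies in $u^p$ or in $u^q$, so (a)--(c) are inherited. For the chain condition use the $\Delta$-system lemma. As $\kappa^{<\kappa}=\kappa$, there are at most $\kappa$ conditions with a given set of vertices.

\medskip
It remains to prove $(\beta)$, for which we need an amalgamation that does add edges.

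\begin{claim}\label{edge}
Assume:
\begin{enumerate}
\item[(i)] $p\in\bP$, $w\subseteq u^p$, $x\in u^p\setminus w$ and $\eta<\kappa$, and $C^p(z)\subseteq\eta+1$ for all $z\in u^p$;
\item[(ii)] $\delta=\eta+1$, and $r$ is obtained from $p\rest w$ by adding $\delta$ to $C(z)$ for every $z\in w$;
\item[(iii)] $q$ extends $r$ and $u^q\cap u^p=w$;
\item[(iv)] $Y\subseteq u^q$ consists of vertices of level $\ge\delta$.
\end{enumerate}
Then $p$ and $q$ have a common extension in which $x$ is adjacent to every member of $Y$.
\end{claim}

\noindent{\em Proof of the Claim:}\quad
All levels in $u^p$ are $\le\eta$. So $r$ is indeed a condition, and $Y\cap w=\emptyset$. Let
\[u=u^p\cup u^q,\qquad E=E^p\cup E^q\cup\{(x,y):y\in Y\}.\]
The old edges keep their labels, and $c(x,y)=\eta$ for $y\in Y$. Let $C(z)=C^q(z)$ for $z\in u^q$, and $C(z)=C^p(z)$ for $z\in u^p\setminus w$. The graphs induced on $u^p$ and on $u^q$ are unchanged.

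We check (b). For edges of $q$ nothing has changed. If $z\in w$ then $C(z)$ end-extends $C^p(z)\cup\{\delta\}$, so $C(z)\cap\delta=C^p(z)$. As all levels in $u^p$ are below $\delta$, clause (b) holds for the edges of $p$. For the new edges it holds because $C(x)\subseteq\eta+1$.

Call a finite clique \emph{old} if it is included in $u^p$ or in $u^q$, and \emph{new} otherwise. Old cliques keep their values of $\rho$; on cliques inside $w$ the two conditions agree. The only edges between $u^p\setminus w$ and $u^q\setminus w$ are the new ones. So a new clique $t$ contains $x$, and $t\setminus\{x\}$ is a clique of $q$ which is included in $w\cup Y$ and meets $Y$. In particular the top $y$ of $t$ is in $Y$. Moreover
\begin{enumerate}
\item[$\otimes$]\quad $c(z,y)\ge\delta$ for every $z\in t\setminus\{x,y\}$.
\end{enumerate}
[Why? By (b) in $q$, applied with $\xi=\delta$ if $z\in w$, and with $\xi=\ell(z)$ if $z\in Y$.] Therefore $m(t)=\eta$.

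The condition $q$ has fewer than $\kappa$ finite nonempty cliques. By Claim \ref{wf} there is a function $\rk$ from them to $\kappa$ such that $\rk(t')<\rk(s')$ whenever $s'\subsetneq t'$ have the same top. For a new clique $t$ define
\[\rho(t)=\rk(t\setminus\{x\}).\]

We check (c). Let $s\subsetneq t$ have the same top $y$, with $m(s)=m(t)$. If $t$ is old, then $s$ and $t$ both lie in $p$ or both lie in $q$, and we are done. Suppose $t$ is new. Then $m(s)=\eta<\delta$, so $x\in s$ by $\otimes$. As $s$ contains both $x$ and $y$, it is new as well, and
\[\rho(t)=\rk(t\setminus\{x\})<\rk(s\setminus\{x\})=\rho(s).\]
So we have defined a condition, and it extends both $p$ and $q$. This proves the Claim.

\medskip
Now suppose that $(p,a)\in\bP\times\bA$ forces $\dot X$ to be as in $(\beta)$. We find an extension of $(p,a)$ and a $\delta$ which it forces to be as required; by density this is enough.

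More than $\kappa$ vertices are forced into $\dot X$ by some extension of $(p,a)$. So for $\varepsilon<\kappa^+$ we can choose extensions $(p_\varepsilon,a_\varepsilon)$ of $(p,a)$, and pairwise distinct vertices $x_\varepsilon\in u^{p_\varepsilon}$, such that $(p_\varepsilon,a_\varepsilon)\Vdash x_\varepsilon\in\dot X$. Thinning out, we may assume:
\begin{enumerate}
\item[(1)] the sets $u^{p_\varepsilon}$ form a $\Delta$-system with root $w$, and $x_\varepsilon\notin w$;
\item[(2)] $p_\varepsilon\rest w$ does not depend on $\varepsilon$;
\item[(3)] for one $\eta<\kappa$ we have $C^{p_\varepsilon}(z)\subseteq\eta+1$ for all $\varepsilon$ and all $z\in u^{p_\varepsilon}$.
\end{enumerate}
Let $\delta=\eta+1$, and let $r$ be obtained from $p_\varepsilon\rest w$ as in (ii) of Claim \ref{edge}. Since $u^p\subseteq w$, the condition $r$ extends $p$.

There is $a^*$ extending $a$ such that every extension of $a^*$ is compatible with $a_\varepsilon$ for $\kappa^+$ many $\varepsilon$. [Why? Otherwise, among the extensions of $a$, those compatible with $a_\varepsilon$ for at most $\kappa$ many $\varepsilon$ are dense. A maximal antichain of them has at most $\kappa$ members. Then some $a_\varepsilon$ is incompatible with all its members, although $a_\varepsilon$ extends $a$.]

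We show that $(r,a^*)$ forces $\delta$ to be as required. Let $(q,a')$ extend $(r,a^*)$, and let $Y\in\bV$ be a set of fewer than $\kappa$ vertices of level $\ge\delta$. Extending $q$, we may assume $Y\subseteq u^q$. By (1), $u^{p_\varepsilon}\cap u^q=w$ for all but fewer than $\kappa$ many $\varepsilon$. Choose such an $\varepsilon$ for which $a_\varepsilon$ and $a'$ have a common extension $a''$. Claim \ref{edge} gives a common extension $q'$ of $p_\varepsilon$ and $q$ in which $x_\varepsilon$ is adjacent to every member of $Y$. Then $(q',a'')$ forces that $x_\varepsilon$ is a common neighbour of $Y$ in $\dot X$.
\end{proof}

\begin{remark}\label{plus}
The forcing $\bP$ preserves cofinalities and adds no sequences of length $<\kappa$. Taking $\bA$ trivial, we see that in $\bV^{\bP}$ the graph $\Gamma$ satisfies
\begin{enumerate}
\item[$\oplus$] for every set $X$ of $\kappa^+$ vertices there is $\delta<\kappa$ such that any set of fewer than $\kappa$ vertices of level $\ge\delta$ has a common neighbour in $X$.
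\end{enumerate}
So an independent set either has cardinality $\le\kappa$ or has bounded levels. In particular $\Gamma$ is a $(\kappa,\chi)$-witness.
\end{remark}

\begin{proposition}\label{robust}
A short $(\kappa,\chi)$-graph satisfying $\oplus$ remains a $(\kappa,\chi)$-witness in every $\kappa$-c.c.\ forcing extension.
\end{proposition}

\begin{proof}
Shortness is preserved by Remark \ref{basic}(1). Suppose that $a$ forces $\dot X$ to be wide and independent. Choose a set $X$ of $\kappa^+$ vertices, each forced into $\dot X$ by some extension of $a$, and let $\delta$ be given by $\oplus$ for $X$.

By induction on $\zeta<\kappa$ we choose $x_\zeta$, $a_\zeta$ and $y_\zeta$. Let $x_\zeta\in X$ be a common neighbour of $\{y_\xi:\xi<\zeta\}$. Then choose an extension $a_\zeta$ of $a$ and a vertex $y_\zeta$ of level $\ge\delta$ such that $a_\zeta\Vdash x_\zeta,y_\zeta\in\dot X$. For $\xi<\zeta$ the vertices $y_\xi$ and $x_\zeta$ are adjacent, so $a_\xi$ and $a_\zeta$ are incompatible. This contradicts the $\kappa$-c.c.
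\end{proof}

For $\kappa=\aleph_1$ a witness can also be built by hand from Cohen subsets.

\begin{proposition}\label{cohen}
Assume {\rm CH} and $\chi\ge\aleph_2$.
\begin{enumerate}
\item Suppose there are sets $A_x\subseteq\omega_1$, for $x\in\omega_1\times\chi$, such that
\begin{enumerate}
\item[$\odot$] for every set $X$ of $\aleph_2$ vertices there are arbitrarily large $\gamma<\omega_1$ with the following property: for each $\delta\in(\gamma,\omega_1)$, some $x\in X$ has $A_x\cap[\gamma,\delta]=\{\gamma,\delta\}$.
\end{enumerate}
Then there is an $(\aleph_1,\chi)$-witness.
\item After adding $\chi$ Cohen subsets of $\omega_1$ with countable conditions, {\rm CH} still holds and the generic sets satisfy $\odot$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)\quad Call a sequence $\langle[i_n,\gamma_n]:n<\omega\rangle$ of intervals of countable ordinals a \emph{ladder} if $i_n\le\gamma_n<i_{n+1}$ for all $n$. By CH we can list the ladders as $\langle\sigma_\xi:\xi<\omega_1\rangle$.

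For each infinite $\delta<\omega_1$ enumerate $\{\sigma_\xi:\xi<\delta\}$ in order type $\omega$. Choose a term $I^\delta_k$ of the $k$-th ladder so that
\begin{enumerate}
\item[$\boxtimes$]\quad if $j<k$ and $I^\delta_j\cap I^\delta_k\ne\emptyset$, then $\max I^\delta_k<\max I^\delta_j$.
\end{enumerate}
[Why is this possible? Let $\beta$ be the supremum of the $k$-th ladder. Take a term lying above those of the finitely many ordinals $\max I^\delta_j$, $j<k$, which are below $\beta$.]

Let $\ell(x)=i<\delta=\ell(y)$. We join $x$ and $y$ if and only if $\delta$ is infinite, $\delta\in A_x$, the set $A_x\cap\delta$ has a largest member $\gamma\ge i$, and $[i,\gamma]$ is one of the intervals $I^\delta_k$.

The graph is short. For suppose $\{x_n:n<\omega\}$ is a clique of neighbours of $y$, with levels $i_0<i_1<\dots<\delta=\ell(y)$. Let $J_n=[i_n,\max(A_{x_n}\cap\delta)]$. The $J_n$ are distinct, and each is some $I^\delta_k$. If $n<n'$ then $i_{n'}\in A_{x_n}\cap\delta$, because $x_n$ and $x_{n'}$ are adjacent. So $i_{n'}\in J_n\cap J_{n'}$. Thus infinitely many of the $I^\delta_k$ meet pairwise, and $\boxtimes$ gives an infinite decreasing sequence of ordinals.

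Now let $X$ be wide. Let $X_i$ be its part on level $i$, and let $S=\{i:|X_i|\ge\aleph_2\}$, an unbounded subset of $\omega_1$. Choose a ladder $\langle[i_n,\gamma_n]:n<\omega\rangle$ such that $i_n\in S$ and $\gamma_n$ is as in $\odot$ for a subset of $X_{i_n}$. This ladder is some $\sigma_\xi$. Take an infinite $\delta\in S$ above $\xi$ and above all the $\gamma_n$. For some $n$, the interval $[i_n,\gamma_n]$ is one of the $I^\delta_k$. By $\odot$ some $x\in X_{i_n}$ has $A_x\cap[\gamma_n,\delta]=\{\gamma_n,\delta\}$. This $x$ is adjacent to every member of $X_\delta$, so $X$ is not independent.

\medskip
\noindent(2)\quad No reals are added, so CH is preserved. Index the generic sets by $\omega_1\times\chi$ and identify them with their characteristic functions. Given $X$ of cardinality $\aleph_2$, let
\[T=\{A_x\rest\gamma:x\in X,\ \gamma<\omega_1\}\subseteq{}^{<\omega_1}2.\]
By CH and the $\aleph_2$-c.c., $T$ belongs to the extension generated by some $\aleph_1$ of the coordinates. For $x\in X$ outside these coordinates, $A_x$ is generic over that extension and is a branch of $T$. So the complement of $T$ is not dense in ${}^{<\omega_1}2$, that is, $T$ contains all extensions of some $t$. Every $\gamma$ above the length of $t$ is as required in $\odot$.
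\end{proof}

We can now put the cofinalities together.

\begin{conclusion}\label{easton}
Assume GCH. Let $F$ be a non-decreasing class function from the infinite regular cardinals to the cardinals, with $\cf(F(\kappa))>\kappa$ for all $\kappa$. Then there is a class forcing extension with the same cofinalities in which:
\begin{enumerate}
\item[(a)] $2^\kappa=F(\kappa)$ for every infinite regular $\kappa$;
\item[(b)] for every infinite cardinal $\lambda$, the relation $(*)_\lambda$ holds if and only if $\cf(\lambda)>\aleph_0$ and either $\lambda$ is regular or $2^{\cf(\lambda)}<\lambda$.
\end{enumerate}
\end{conclusion}

\begin{proof}
Let $\bP_{\aleph_0}$ add $F(\aleph_0)$ Cohen reals, and let $\bP_\kappa=\bP(\kappa,F(\kappa))$ for regular uncountable $\kappa$. Force with the Easton product of the $\bP_\kappa$, and let $G$ be generic.

For regular $\kappa$ the part $\bP_{>\kappa}$ is $\kappa^+$-closed, and the part $\bP_{\le\kappa}$ has cardinality at most $F(\kappa)$. A condition of $\bP_{\le\kappa}$ mentions fewer than $\kappa$ vertices and Cohen coordinates in all. So by the $\Delta$-system lemma and Claim \ref{cc}, $\bP_{\le\kappa}$ satisfies the $\kappa^+$-c.c. Also $\bP_\kappa$ adds $F(\kappa)$ subsets of $\kappa$. These are the facts on which the proof of Easton's theorem rests (see \cite[Theorem 15.18]{Je}). It shows that $\bV[G]$ is a model of ZFC with the same cofinalities, that (a) holds, and that each of its sets lies in $\bV[G_{\le\theta}]$ for some regular $\theta$.

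By the results quoted in the introduction, for (b) we need only show that $(*)_\lambda$ fails when $\aleph_0<\kappa=\cf(\lambda)<\lambda\le F(\kappa)$. By Remark \ref{basic} it suffices to show that the graph $\Gamma$ added by $\bP_\kappa$ has no wide independent set in $\bV[G]$.

Let $X$ be wide, say $X\in\bV[G_{\le\theta}]$ with $\theta>\kappa$, and let $\bV'=\bV[G_{(\kappa,\theta]}]$. This model has no new $\kappa$-sequences. So in $\bV'$ we still have $\kappa^{<\kappa}=\kappa$ and $\bP_\kappa=\bP(\kappa,F(\kappa))$. By the same $\Delta$-system argument, $\bP_{<\kappa}$ satisfies the $\kappa^+$-c.c.\ there. Now
\[\bV[G_{\le\theta}]=\bV'[G_\kappa\times G_{<\kappa}],\]
and $|X|>\kappa$. Apply clause $(\beta)$ of Theorem \ref{main} in $\bV'$ with $\bA=\bP_{<\kappa}$. It shows that every vertex of high enough level has a neighbour in $X$. As $X$ contains such vertices, it is not independent.
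\end{proof}

\begin{conclusion}\label{more}
Each of the following is consistent, the first three relative to ZFC and the last relative to a supercompact cardinal.
\begin{enumerate}
\item CH holds and $\aleph_{\omega_1}\not\to(\aleph_{\omega_1},\omega+1)^2$.
\item $2^{\aleph_0}\not\to(2^{\aleph_0},\omega+1)^2$.
\item Martin's Axiom holds, $2^{\aleph_0}>\aleph_{\omega_1}$, and $(*)_\lambda$ fails for every singular $\lambda<2^{\aleph_0}$ of cofinality $\aleph_1$.
\item $(*)_\lambda$ fails for some $\lambda$ whose cofinality is supercompact.
\end{enumerate}
\end{conclusion}

\begin{proof}
For (1) use Proposition \ref{cohen} with $\chi=\aleph_{\omega_1}$. For (2) use Conclusion \ref{easton} with $F(\aleph_0)=\aleph_{\omega_1}$.

For (3) start with GCH and a regular $\chi>\aleph_{\omega_1}$, and force with $\bP(\aleph_1,\chi)$. Then $\chi^{<\chi}=\chi$ still holds, so some c.c.c.\ forcing gives Martin's Axiom with $2^{\aleph_0}=\chi$ (see \cite[Theorem 16.13]{Je}). Apply Remark \ref{plus} and Proposition \ref{robust}.

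For (4), by Laver \cite{La} we may assume that $\kappa$ stays supercompact after any $\kappa$-directed closed forcing. Force with $\bP(\kappa,\lambda)$, where $\lambda=\kappa^{+\kappa}$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item Forcing over a model of GCH with $\bP(\aleph_2,\aleph_{\omega_2})$ adds no countable sequences. So $(*)_\lambda$ can fail for $\lambda=\aleph_{{\mathfrak c}^+}$ while $\nu^{\aleph_0}<\lambda$ for all $\nu<\lambda$. This improves $\aleph_1$ to $\omega+1$ in the result of \cite{ShSt258} mentioned in the introduction.
\item The forcing $\bP(\mu^+,\chi)$ can take the place of the Levy collapse in the construction of \cite{MgSh}. Like that collapse it adds no $\mu$-sequences, so the measures on $\mu$ and the Magidor forcing are unchanged. The rest of their forcing satisfies the $\mu^+$-c.c., so Proposition \ref{robust} applies. Thus, from their large cardinal hypothesis, $(*)_\lambda$ can fail with $\cf(\lambda)=\mu^+$, where $\mu$ is a singular strong limit cardinal and $2^\mu>\mu^+$.
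\end{enumerate}
\end{remark}

\end{document}
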